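\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
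\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coker}{\operatorname{Coker}}
\newcommand{\lin}{\operatorname{lin}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}

\begin{document}
\title{Periodic Modules and Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study modules with bounded Betti numbers over Gorenstein isolated singularities. We show that Eisenbud's periodicity conjecture and Auslander's conjecture on vanishing of cohomology both fail for the Pl\"ucker algebra of $\Gr(2,6)$, for the cones over the spinor tenfold and the Lagrangian Grassmannian $\operatorname{LG}(3,6)$, and for cones over K3 surfaces of every genus $g\geq 7$. We also show that periods over a fixed local ring need not be bounded: each of these rings has a module of period $2\ell$ for all but finitely many primes $\ell$. The same conclusions hold modulo any homogeneous regular sequence. They come from a family of modules, parametrized by a pair of K3 surfaces, on which the syzygy operator acts as an automorphism of infinite order.
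\end{abstract}

\section{Introduction}

Let $R$ be a Noetherian local ring and $M$ a finitely generated $R$-module. When $R$ is a complete intersection, Eisenbud \cite{Eis} proved that if the Betti numbers of $M$ are bounded, then the minimal free resolution of $M$ is eventually periodic of period at most $2$. He conjectured the same for every local ring. A second finiteness statement, conjectured by Auslander for Artin algebras, says that each module $N$ admits an integer $b$ such that
$$\Ext^i_R(N,M)=0 \ \text{ for } i\gg0 \quad\Longrightarrow\quad \Ext^i_R(N,M)=0\ \text{ for } i>b .$$
Gorenstein rings for which $b$ can be chosen independently of $N$ are the AB rings of Huneke and Jorgensen \cite{HJ}. Both statements hold for complete intersections, and for Gorenstein rings of codimension at most $4$ by \cite{Avr} and \cite{Seg}.

Neither statement holds in general. For each nonzero scalar $\alpha$, Gasharov and Peeva \cite{GP} wrote down an Artinian Gorenstein ring of length $12$ and a module with constant Betti numbers whose period is the order of $\alpha$. If $\alpha$ has infinite order, the module is not periodic, and Jorgensen and \c{S}ega \cite{JS} used the same rings to disprove Auslander's conjecture. For recent counterexamples to related statements, see \cite{LN} and \cite{TP}.

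These examples leave two problems. First, they are Artinian rings given by specially chosen equations. Their behavior passes to deformations, so examples of positive dimension exist, but this does not decide the conjectures for normal isolated singularities or for the rings of classical invariant theory. Second, the construction of \cite{GP} uses a new ring for each new period. It leaves open a weaker form of Eisenbud's conjecture, namely that over a \emph{fixed} ring the periods of periodic modules are bounded. We know of no earlier answer to either problem.

We answer both in the negative. Let $A$ be the homogeneous coordinate ring of the spinor tenfold in $\PP^{15}$, of $\Gr(2,6)\subset\PP^{14}$, or of $\operatorname{LG}(3,6)\subset \PP^{13}$. These are factorial Gorenstein rings with an isolated rational singularity, and the second is the ring of $\operatorname{SL}_2$-invariants of six vectors in the plane. We prove that $A$ has nonperiodic modules with constant Betti numbers, that it has modules of period $2\ell$ for all but finitely many primes $\ell$, and that it fails Auslander's condition (see Theorem \ref{thm:main} and Corollary \ref{cor:classical}). The same is true for the cone over a suitable K3 surface of any genus $g\geq7$, and for every quotient of these rings by a homogeneous regular sequence. In particular, it is true for the canonical ring of a general curve of genus $7$, $8$ or $9$. The case $g=7$ has codimension $5$, the smallest possible for a Gorenstein ring.

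In \cite{GP}, taking syzygies multiplies a parameter by $\alpha$. Our method replaces this parameter by a point of a moduli space of rank $2$ bundles on a K3 surface. The moduli space is again a K3 surface, and the second syzygy acts on it by an automorphism having an eigenvalue greater than $1$ on cohomology. The Lefschetz formula then produces periodic points of large period. Several ingredients are borrowed. The stability of the kernel bundles in Lemma \ref{lem:kernel} is a case of an argument of Yoshioka \cite{Yos}. The isometry $\Psi$ of Proposition \ref{prop:cohomology} comes from a spherical twist composed with a line bundle twist; this composition is related to graded singularity categories by Orlov \cite{Orl}, and its spectral radius was studied by Ouchi \cite{Ouc}. The count of periodic points follows Shub and Sullivan \cite{SS}, and testing a complex against a module of Loewy length $2$ is an idea from \cite{JS}.

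Section \ref{sec:background} collects the definitions and the published results that we need, and fixes a K3 surface in each genus. In Section \ref{sec:K3} we construct the bundles and study the dynamics of the syzygy operator on their moduli. In Section \ref{sec:rings} we transfer this information to all rings that share a linear section with the K3 surface, prove the main theorem, and end with a question.

\section{Periodic Modules, Kronecker Representations, and K3 Surfaces}\label{sec:background}

This section contains no new results. We recall the two conjectural properties, and then the facts about tuples of matrices, sheaves on K3 surfaces, and canonical curves that will be used later.

\begin{notation}
Rings are standard graded $\CC$-algebras, and modules are finitely generated and graded. The symbol $\Omega_R M$ denotes the first syzygy in a minimal free resolution of $M$. Two modules are called \emph{isomorphic} if they become so after localizing at the irrelevant maximal ideal. All of our conclusions are therefore statements about the corresponding local rings.
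\end{notation}

\begin{definition}
A nonzero module $M$ is \emph{periodic} if $\Omega^p_RM\cong M$ for some $p\geq1$, and the least such $p$ is its \emph{period}. It is \emph{eventually periodic} if some syzygy of $M$ is periodic.

The ring $R$ satisfies \emph{Auslander's condition} if for every module $N$ there is an integer $b$ with the following property: whenever $\Ext^i_R(N,M)=0$ for $i\gg0$, one has $\Ext^i_R(N,M)=0$ for all $i>b$. Every AB ring satisfies this condition.
\end{definition}

We will distinguish modules by the linear parts of their differentials, viewed as representations of a Kronecker quiver.

\begin{definition}
Let $V$ be a finite-dimensional vector space. A \emph{$V$-representation} is a linear map $d\colon U_1\to U_0\otimes V$, where $\dim U_1=\dim U_0<\infty$. Consider the pairs of subspaces $U_i'\subseteq U_i$ with $d(U_1')\subseteq U_0'\otimes V$. The representation is \emph{semistable} if $\dim U_1'\leq\dim U_0'$ for all such pairs. It is \emph{stable} if it is nonzero and the inequality is strict for all pairs other than $(0,0)$ and $(U_1,U_0)$.

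Given a linear map $\nu\colon V\to \operatorname{Mat}_m(\CC)$ with $m\geq 1$, let $d_\nu\colon U_1\otimes\CC^m\to U_0\otimes\CC^m$ be the induced map.
\end{definition}

\begin{theorem}[\cite{Kin}, \cite{DW}]\label{thm:king}
The following hold.
\begin{enumerate}[(a)]
\item Semistable $V$-representations form an abelian category of finite length which is closed under extensions. Its simple objects are the stable representations.
\item If $d$ is semistable, then $d_\nu$ is invertible for some $\nu$.
\item Semistable representations of a fixed dimension have a projective coarse moduli space, in which nonisomorphic stable representations define distinct points. For each $\nu$, the locus where $d_\nu$ is invertible is an affine open subset.
\end{enumerate}
\end{theorem}

Now let $X$ be a complex projective K3 surface with an ample class $H$; stability of sheaves will mean slope stability with respect to $H$. Give $\widetilde H=H^0(X,\QQ)\oplus H^2(X,\QQ)\oplus H^4(X,\QQ)$ the Mukai pairing
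$$\langle (r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-r's .$$
The Mukai vector of a sheaf is $v(\cF)=\operatorname{ch}(\cF)\sqrt{\operatorname{td}_X}$. If $v(\cF)=(r,c,s)$, then $\chi(\cF)=r+s$.

A \emph{quasi-family} of stable sheaves $\cE_y$ over a smooth projective variety $Y$ is a $Y$-flat sheaf $\cU$ on $X\times Y$ with fibers $\cE_y^{\oplus t}$ for some fixed $t\geq1$. Let $\kappa(\cU)\in\widetilde H\otimes H^2(Y,\QQ)$ be the corresponding K\"unneth component of $\frac1t\operatorname{ch}(\cU)\sqrt{\operatorname{td}_X}$.

\begin{theorem}[\cite{Muk}; see also {\cite[\S\S4.6, 6.1]{HL}}]\label{thm:mukai}
The following hold.
\begin{enumerate}[(a)]
\item Every stable sheaf $\cF$ on $X$ satisfies $\langle v(\cF),v(\cF)\rangle\geq-2$.
\item Let $v$ be a primitive integral algebraic vector of positive rank with $\langle v,v\rangle=0$, and assume that every semistable sheaf with Mukai vector $v$ is stable. Then the moduli space $Y$ of these sheaves is a (nonempty) K3 surface. A universal family exists \'etale locally on $Y$, and a quasi-family $\cU$ with the tautological fibers exists globally. The map
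$$\theta\colon v^\perp/\QQ v\to H^2(Y,\QQ),\qquad w\mapsto\langle w,\kappa(\cU)\rangle,$$
is an isomorphism of Hodge structures, and does not depend on the choice of $\cU$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Muk7}, \cite{Muk8}, \cite{Muk9}]\label{thm:curves}
Let $\Gamma$ be a smooth projective curve. If $\Gamma$ has genus $7$ and no $g^1_4$, then its canonical model is a transversal linear section of the spinor tenfold in $\PP^{15}$. The same holds for genus $8$ and no $g^2_7$ with $\Gr(2,6)\subset\PP^{14}$, and for genus $9$ and no $g^1_5$ with $\operatorname{LG}(3,6)\subset\PP^{13}$.
\end{theorem}

\begin{setup}\label{set:K3}
Fix $g\geq7$. Let $X$ be a complex K3 surface with $\operatorname{Pic}X=\ZZ H\oplus\ZZ\delta$, where $H$ is ample and
$$H^2=2g-2,\qquad H\cdot\delta=0,\qquad \delta^2=10-2g .$$
Write $\cF(j)=\cF\otimes\cO_X(jH)$, and define $\deg\cF=c_1(\cF)\cdot H/(2g-2)$. This number is always an integer. Let $R=\bigoplus_jH^0(\cO_X(j))$, choose $h\in R_1$ defining a smooth curve $\Gamma\subset X$, and put $\overline R=R/(h)$ and $V=\overline R_1$.

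Finally, let $C_\pm=H\pm\delta$ and $v_\pm=(2,C_\pm,2)$. Let $Y_\pm$ be the moduli space of stable sheaves with Mukai vector $v_\pm$, and let $Y=Y_+\sqcup Y_-$.
\end{setup}

\begin{remark}\label{rem:setup}
Such a surface exists. The lattice is even of signature $(1,1)$, so it is the Picard lattice of a projective K3 surface \cite{Mor}. Since $\delta^2\leq-4$, no class of square $-2$ is orthogonal to $H$. Hence $H$ is ample after a change of sign and a sequence of reflections. Every curve on $X$ meets $H$ in a multiple of $2g-2$, so $H$ is very ample and projectively normal by \cite{SD}. Thus $R$ is a standard graded Gorenstein ring of dimension $3$ with an isolated singularity, and $\overline R$ is the canonical ring of the genus $g$ curve $\Gamma$.

We have $C_\pm^2=8$, so $v_\pm$ is primitive and isotropic. A semistable sheaf of rank $2$ and degree $1$ is stable, because degrees are integers. By Theorem \ref{thm:mukai}, both $Y_+$ and $Y_-$ are K3 surfaces.
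\end{remark}

\section{The Syzygy Operator Is an Automorphism of Infinite Order}\label{sec:K3}

We keep the notation of Setup \ref{set:K3} throughout this section. We first show that taking the kernel of the evaluation map interchanges $Y_+$ and $Y_-$. We then compute the action of this operation on cohomology and find its periodic points. The section ends with the properties of the presentation matrices that are needed in Section \ref{sec:rings}.

Two simple facts will be used repeatedly. A nonzero effective divisor has degree at least $1$. Consequently, a nonzero section of a line bundle of degree $0$ vanishes nowhere.

\begin{lemma}\label{lem:kernel}
Let $\cE\in Y_\pm$. Then:
\begin{enumerate}[(a)]
\item $\cE$ is locally free, and any two linearly independent sections of $\cE$ are generically independent;
\item $h^0(\cE)=4$ and $h^1(\cE)=h^2(\cE)=0$;
\item there is a bundle $\psi\cE\in Y_\mp$ and an exact sequence
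\begin{equation}\label{eq:ev}
0\to(\psi\cE)(-1)\to H^0(\cE)\otimes\cO_X\to\cE\to0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $C=C_\pm$. The double dual of $\cE$ is stable with Mukai vector $(2,C,2+l)$, where $l$ is the length of $\cE^{**}/\cE$. This vector has square $-4l$, so $l=0$ by Theorem \ref{thm:mukai}(a). If two independent sections were generically dependent, they would lie in a line bundle contained in $\cE$. That line bundle would have degree at least $1$, contradicting stability. This proves (a).

By stability, $H^2(\cE)=\Hom(\cE,\cO_X)^*=0$. Hence $n:=h^0(\cE)\geq\chi(\cE)=4$. Let $\cG$ and $\cK$ be the image and the kernel of the evaluation map $\cO_X^n\to\cE$. By (a), $\cG$ has rank $2$. If $\deg\cG\leq0$, then $h^0(\det\cG)\leq1$. The map $\bigwedge^2H^0(\cE)\to H^0(\det\cG)$ then kills a nonzero decomposable vector, contradicting (a). So $\deg\cG=1$, and $\cE/\cG$ has finite length, say $l$. The sheaf $\cK$ is locally free of rank $n-2$ and degree $-1$, and $H^0(\cK)=0$.

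We claim that $\cK$ is stable. Let $\cK'\subset\cK$ be a saturated subsheaf of rank $r$, with $0<r<n-2$. It is locally free, and a general projection $\cO_X^n\to\cO_X^r$ is injective on it. Hence $\deg\cK'\leq0$. If equality held, the projection would restrict to an isomorphism $\cK'\cong\cO_X^r$, contradicting $H^0(\cK)=0$. So the slope of $\cK'$ is at most $-1/r<-1/(n-2)$, which proves the claim.

Now $v(\cK)=(n-2,-C,n-2+l)$, so Theorem \ref{thm:mukai}(a) gives
$$8-2(n-2)(n-2+l)\geq-2 .$$
Since $n\geq4$, this forces $n=4$ and $l=0$. This proves (b). Finally, $C\cdot H=H^2$ gives $v(\cK(1))=(2,2H-C,2)=v_\mp$, so we may take $\psi\cE=\cK(1)$.
\end{proof}

\begin{prop}\label{prop:modules}
The map $\psi$ is an automorphism of $Y$ which interchanges $Y_+$ and $Y_-$. For $\cE\in Y$, the module $M_\cE=\bigoplus_jH^0(\cE(j))$ is maximal Cohen--Macaulay over $R$, and there is an exact sequence
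$$0\to M_{\psi\cE}(-1)\to R^4\to M_\cE\to0 .$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:kernel}(b) and base change, the sequence \eqref{eq:ev} can be formed in families. Hence $\psi$ is a morphism. The assignment $\cE\mapsto\cE^\dagger:=\cE^*(1)$ is an involution of $Y$. Dualizing \eqref{eq:ev} gives
$$0\to\cE^\dagger(-1)\to\cO_X^4\to(\psi\cE)^\dagger\to0 .$$
Since $H^0(\cE^*)=0$, this is the evaluation sequence of $(\psi\cE)^\dagger$. So $\cE\mapsto(\psi\cE)^\dagger$ is also an involution, and $\psi$ is an automorphism.

We know that $H^1(\cE)=0$. For $j\geq1$, the sequence \eqref{eq:ev} embeds $H^1(\cE(j))$ in $H^2((\psi\cE)(j-1))$, which vanishes by stability. For $j\leq-1$, Serre duality gives $H^1(\cE(j))^*=H^1(\cE^\dagger(-j-1))=0$. Thus $H^1(\cE(j))=0$ for all $j$ and all $\cE\in Y$. It follows that $M_\cE$ is maximal Cohen--Macaulay, and that every twist of \eqref{eq:ev} is exact on global sections.
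\end{proof}

In particular, $M_\cE$ has a linear resolution in which every free module has rank $4$. Let $\sigma$ denote the restriction of $\psi^2$ to $Y_+$.

\begin{prop}\label{prop:cohomology}
Let $\lambda>1$ be the larger root of $t^2-(g-3)t+1$. The space $\NS(Y_+)_\QQ$ has dimension $2$, and $\sigma^*$ acts on it with eigenvalues $\lambda^2$ and $\lambda^{-2}$. The remaining $20$ eigenvalues of $\sigma^*$ on $H^2(Y_+,\QQ)$ are equal to $1$.
\end{prop}

\begin{proof}
Define an isometry of $\widetilde H$ by $\Psi(r,c,s)=e^H\cdot(s,-c,r)$. It interchanges $v_+$ and $v_-$. Let $\cU$ be a quasi-family over $Y_\pm$ as in Theorem \ref{thm:mukai}, and let $p\colon X\times Y_\pm\to Y_\pm$ be the projection. The sheaf
$$\cU'=\ker(p^*p_*\cU\to\cU)\otimes\cO_X(1)$$
is a quasi-family of the bundles $\psi\cE$. We have $(s,-c,r)=(r+s)\,v(\cO_X)-(r,c,s)$, and the higher direct images of $\cU$ vanish. Hence the Grothendieck--Riemann--Roch theorem gives $\kappa(\cU')=(\Psi\otimes1)\kappa(\cU)$.

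Write $\theta_\pm$ for the isomorphism attached to $Y_\pm$. As $\psi$ is an isomorphism, we may use $\cU'$ to compute $\theta_\mp$. For $w\in v_\pm^\perp$ this gives
$$\psi^*\theta_\mp(\Psi w)=\langle\Psi w,\kappa(\cU')\rangle=\langle w,\kappa(\cU)\rangle=\theta_\pm(w).$$
So $\theta_+$ identifies $\sigma^*$ with the action of $\Psi^{-2}$ on $v_+^\perp/\QQ v_+$.

On the orthogonal complement of $H$ in $H^2(X,\QQ)$, the map $\Psi$ is multiplication by $-1$. On the space of vectors $(r,aH,s)$, it is given by
$$(r,a,s)\mapsto\big(s,\ s-a,\ r-(2g-2)a+(g-1)s\big).$$
This map has trace $g-2$ and determinant $1$, and it fixes $u=(2,H,2)$. Since $\langle u,u\rangle=2g-10\neq0$, the orthogonal complement $P$ of $u$ in this space is an invariant plane complementary to $u$. On $P$ the characteristic polynomial is $t^2-(g-3)t+1$.

Let $T\subset H^2(X,\QQ)$ be the orthogonal complement of $H$ and $\delta$. It has dimension $20$ and contains no nonzero Hodge classes. The vector $v_+=u+\delta$ is isotropic in the nondegenerate plane spanned by $u$ and $\delta$. Therefore $v_+^\perp/\QQ v_+=P\oplus T$, and its space of Hodge classes is $P$. The result follows.
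\end{proof}

\begin{cor}\label{cor:orbits}
The following hold.
\begin{enumerate}[(a)]
\item No irreducible curve in $Y$ is preserved by a nonzero power of $\psi$.
\item All but countably many points of $Y$ have infinite $\psi$-orbit.
\item For all but finitely many primes $\ell$, there is a $\psi$-orbit with exactly $2\ell$ elements.
\end{enumerate}
\end{cor}

\begin{proof}
A curve as in (a) would give a nonzero class in $\NS(Y_+)_\QQ$ fixed by a nonzero power of $\sigma^*$. Proposition \ref{prop:cohomology} rules this out, and it also shows that $\sigma$ has infinite order. So the fixed scheme $\Fix(\sigma^n)$ is finite for every $n\geq1$, which gives (b). By the Lefschetz formula, its length is
\begin{equation}\label{eq:lefschetz}
22+\lambda^{2n}+\lambda^{-2n}.
\end{equation}

Let $y$ be a fixed point of $\sigma$, and let $z=(z_1,z_2)$ be local coordinates at $y$. Write $\m_y$ for the maximal ideal at $y$ and $D$ for the derivative of $\sigma$ there. The entries of $w=z\circ\sigma-z$ generate the ideal $J$ of $\Fix(\sigma)$ at $y$. Taylor's formula gives $w\circ\sigma\equiv Dw$ modulo $\m_yJ$. Therefore
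$$z\circ\sigma^\ell-z=\sum_{i=0}^{\ell-1}w\circ\sigma^i\equiv(1+D+\cdots+D^{\ell-1})\,w\pmod{\m_yJ}.$$
For $\ell$ prime, this matrix is invertible unless $D$ has a primitive $\ell$th root of unity as an eigenvalue. When it is invertible, $\Fix(\sigma^\ell)$ and $\Fix(\sigma)$ agree at $y$ by Nakayama's lemma.

There are only finitely many $y$. So for all but finitely many primes $\ell$, the two schemes agree at every fixed point of $\sigma$. Since \eqref{eq:lefschetz} increases strictly with $n$, the scheme $\Fix(\sigma^\ell)$ contains a further point. Its $\sigma$-orbit has $\ell$ elements, so its $\psi$-orbit has $2\ell$.
\end{proof}

Reducing the presentation matrix of $M_\cE$ modulo $h$ gives a $V$-representation
$$d_\cE\colon H^0(\psi\cE)\to H^0(\cE)\otimes V$$
of dimension $4$. It presents the module $\overline M_\cE:=M_\cE/hM_\cE$, whose associated sheaf is $\cE|_\Gamma$.

\begin{lemma}\label{lem:kronecker}
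Let $\cE,\cF\in Y$. Then $d_\cE$ is stable. If $d_\cE\cong d_\cF$ and $\cE\neq\cF$, then $\cF=\psi\cE$ and $\cE=\psi\cF$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:kernel}(a), the wedge of two independent sections of $\cE$ is a nonzero section of $\cO_X(C_\pm)$. It does not vanish identically on $\Gamma$, because $C_\pm-H=\pm\delta$ is not effective. So a subspace $U\subseteq H^0(\cE)$ generates a subsheaf of $\cE|_\Gamma$ of rank $\min(\dim U,2)$. The same holds for $\psi\cE$.

Suppose that $d_\cE(U_1')\subseteq U_0'\otimes V$. Then the subsheaf of $(\psi\cE)(-1)|_\Gamma$ generated by $U_1'$ lies in the kernel of $U_0'\otimes\cO_\Gamma\to\cE|_\Gamma$. Comparing ranks gives
$$\min(\dim U_1',2)\leq\max(\dim U_0'-2,0).$$
Thus $U_1'=0$ if $\dim U_0'\leq2$, and $\dim U_1'\leq1$ if $\dim U_0'=3$. This proves stability.

Now assume that $d_\cE\cong d_\cF$, so that $\cE|_\Gamma\cong\cF|_\Gamma$, and that $\cE\neq\cF$. A nonzero map between two of our stable bundles is an isomorphism, so $\Hom(\cE,\cF)=0$. Applying $\Hom(\cE,-)$ to $0\to\cF(-1)\to\cF\to\cF|_\Gamma\to0$ shows that $\Ext^1(\cE,\cF(-1))\neq0$. Since $H^1(\cF(-1))=0$, the sequence \eqref{eq:ev} shows that this group is a quotient of $\Hom(\psi\cE,\cF)$. Hence $\cF=\psi\cE$, and $\cE=\psi\cF$ by symmetry.
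\end{proof}

\begin{cor}\label{cor:divisor}
There exist a linear map $\nu\colon V\to\operatorname{Mat}_m(\CC)$ and a bundle $\cE\in Y$ such that $(d_\cE)_\nu$ is not invertible, while $(d_{\psi^i\cE})_\nu$ is invertible for all $i>0$.
\end{cor}

\begin{proof}
Choose one bundle in each of $Y_+$ and $Y_-$. By Lemma \ref{lem:kronecker} and Theorem \ref{thm:king}(b), each of the two representations is made invertible by some $\nu$. After taking direct sums we may assume that the two matrix sizes agree, and then a general $\nu$ of that size works for both.

Let $Z\subset Y$ be the locus where $(d_\cE)_\nu$ is not invertible. It is locally defined by one equation and contains neither component of $Y$. By Lemma \ref{lem:kronecker}, the morphism from $Y_+$ to the moduli space of Theorem \ref{thm:king}(c) is injective. Since $Y_+$ is a projective surface, its image is not contained in an affine open set. So $Z$ is a nonempty curve.

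Let $Z_0$ be an irreducible component of $Z$. By Corollary \ref{cor:orbits}(a), the curves $\psi^i(Z_0)$ are distinct, so only finitely many of them lie in $Z$. For every other $i$, the set $Z_0\cap\psi^{-i}(Z)$ is finite. Choose $\cE\in Z_0$ outside these countably many points. Then $\psi^i\cE\in Z$ for a finite nonempty set of integers $i$. Replace $\cE$ by $\psi^i\cE$ for the largest one.
\end{proof}

\section{Periodic and Non-Periodic Modules over Isolated Singularities}\label{sec:rings}

We now pass from $\overline R$ to other rings, by first deforming and then cutting by an arbitrary regular sequence. The modules $\overline M_\cE$ need not lift to the deformation, so we use their syzygies over it instead. The bundle $\cE$ will be recovered from the composition factors of the linear part of a resolution.

\begin{setup}\label{set:rings}
Keep the notation of Setup \ref{set:K3}. Let $(A,\m)$ be a standard graded ring with a regular sequence of linear forms $\mathbf x=x_1,\dots,x_c$ such that $A/(\mathbf x)\cong\overline R$. Then $A$ is Gorenstein of dimension $c+2$. Let $\mathbf y=y_1,\dots,y_e$ be any regular sequence of homogeneous elements of $\m$, and put $B=A/(\mathbf y)$. Either sequence may be empty.

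For $\cE\in Y$, define
$$L_\cE=\Omega_A^{c+1}\overline M_\cE\qquad\text{and}\qquad W_\cE=L_\cE/\mathbf yL_\cE .$$
For an $A$-module $L$ with minimal free resolution $G$, let
$$\lin_i(L)\colon G_i\otimes\CC\to (G_{i-1}\otimes\CC)\otimes V$$
be the map induced by the $i$th differential, where we identify $V$ with $\m/((\mathbf x)+\m^2)$. Up to isomorphism, it depends only on the isomorphism class of $L$.
\end{setup}

Since $\overline M_\cE$ has depth $2$, the module $L_\cE$ is maximal Cohen--Macaulay over $A$. Hence $\mathbf y$ is regular on $L_\cE$, the module $W_\cE$ is maximal Cohen--Macaulay over $B$, and the minimal resolution of $L_\cE$ reduces modulo $\mathbf y$ to that of $W_\cE$.

\begin{lemma}\label{lem:transfer}
In the situation of Setup \ref{set:rings}, the following hold for every $\cE\in Y$.
\begin{enumerate}[(a)]
\item $\Omega_AL_\cE\cong L_{\psi\cE}$ and $\Omega_BW_\cE\cong W_{\psi\cE}$.
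\item All Betti numbers of $L_\cE$ over $A$, and of $W_\cE$ over $B$, equal $2^{c+2}$.
\item For $i\geq1$, the representation $\lin_i(L_\cE)$ has a filtration whose factors are the $d_{\psi^{i+c-j}\cE}$ for $0\leq j\leq c$, each occurring $\binom cj$ times.
\item Regard $W_\cE$ as an $A$-module. For $i>e$, the representation $\lin_i(W_\cE)$ has a filtration whose factors are the $d_{\psi^{i+c-j}\cE}$ for $0\leq j\leq c+e$, each occurring $\binom{c+e}j$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
Reducing the sequence of Proposition \ref{prop:modules} modulo $h$ gives an exact sequence
$$0\to\overline M_{\psi\cE}(-1)\to\overline R^4\to\overline M_\cE\to0 .$$
Since $\overline R$ has projective dimension $c$ over $A$, the horseshoe lemma gives an exact sequence in which $\Omega_A^c\overline M_{\psi\cE}$ is the kernel of a surjection from a free module onto $\Omega^c_A\overline M_\cE$. So $\Omega_A^c\overline M_{\psi\cE}$ is the direct sum of $L_\cE$ and a free module. Taking one more minimal syzygy proves (a).

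Let $F$ and $G$ be the minimal resolutions of $\overline M_\cE$ over $\overline R$ and over $A$, respectively. Then $F_i=\overline R(-i)^4$, and the $i$th differential of $F$ is $d_{\psi^{i-1}\cE}$. Since $\mathbf x$ annihilates $\overline M_\cE$,
$$H_j(G\otimes_A\overline R)=\Tor_j^A(\overline M_\cE,\overline R)\cong\overline M_\cE(-j)^{\binom cj}.$$
Resolving these homology modules and taking iterated mapping cones, we obtain a graded free complex $F'$ quasi-isomorphic to $G\otimes_A\overline R$. It has a filtration by subcomplexes whose quotients are $\binom cj$ copies of $F(-j)[j]$, for $0\leq j\leq c$. Each $F'_i$ is generated in degree $i$, so $F'$ is minimal. Hence $F'\cong G\otimes_A\overline R$. Since $\lin_i(L_\cE)=\lin_{i+c+1}(\overline M_\cE)$, this proves (b) and (c).

The minimal $A$-resolution of $W_\cE$ is the tensor product of that of $L_\cE$ with the Koszul complex on $\mathbf y$. Filtering by Koszul degree shows that, for $i>e$, the representation $\lin_i(W_\cE)$ has a filtration in which $\lin_{i-j}(L_\cE)$ occurs $\binom ej$ times. Now (d) follows from (c) and Vandermonde's identity.
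\end{proof}

\begin{prop}\label{prop:period}
In the situation of Setup \ref{set:rings}, let $\cE\in Y$ satisfy $\psi^2\cE\neq\cE$, and let $n\geq1$. Then $\Omega_B^nW_\cE\cong W_\cE$ if and only if $\psi^n\cE=\cE$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:transfer}(a), we have $\Omega^n_BW_\cE\cong W_{\psi^n\cE}$. This gives one implication.

Conversely, suppose that $W_{\psi^n\cE}\cong W_\cE$. Then these modules are also isomorphic over $A$. By Lemma \ref{lem:kronecker}, distinct bundles in the orbit of $\cE$ give nonisomorphic stable representations. So Theorem \ref{thm:king}(a) allows us to compare the factors listed in Lemma \ref{lem:transfer}(d).

Let $\Lambda$ be the free abelian group on the orbit of $\cE$, with $t$ acting as $\psi$. Thus $\Lambda=\ZZ[t^{\pm1}]$ if the orbit is infinite, and $\Lambda=\ZZ[t]/(t^p-1)$ if it has $p$ elements. The comparison gives
$$(t^n-1)(1+t)^{c+e}=0\quad\text{in }\Lambda .$$
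This is impossible for an infinite orbit. For a finite orbit we have $p\geq3$, so a primitive $p$th root of unity $\zeta$ is different from $-1$. Evaluating at $\zeta$ gives $\zeta^n=1$, and therefore $\psi^n\cE=\cE$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $B$ be any ring as in Setup \ref{set:rings}. Then:
\begin{enumerate}[(a)]
\item there is a maximal Cohen--Macaulay $B$-module with constant Betti numbers which is not eventually periodic;
\item for all but finitely many primes $\ell$, there is a maximal Cohen--Macaulay $B$-module which is periodic of period $2\ell$;
\item $B$ does not satisfy Auslander's condition, and in particular is not AB.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), take $W_\cE$ with $\cE$ of infinite orbit. Such an $\cE$ exists by Corollary \ref{cor:orbits}(b). The Betti numbers are constant by Lemma \ref{lem:transfer}(b). Every syzygy is $W_\cF$ for some $\cF$ in the same orbit, and so is not periodic by Proposition \ref{prop:period}. Part (b) follows from Corollary \ref{cor:orbits}(c) and the same proposition.

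For (c), choose $\nu$ and $\cE$ as in Corollary \ref{cor:divisor}. Let $N=N_0\oplus N_1$ be the graded $A$-module with $N_0=N_1=\CC^m$, on which linear forms act through $A_1\to V\xrightarrow{\nu}\operatorname{Mat}_m(\CC)$. For every $A$-module $L$ and every $i\geq1$,
$$\Tor_i^A(L,N)\cong\ker\big(\lin_i(L)_\nu\big)\oplus\coker\big(\lin_{i+1}(L)_\nu\big).$$
For $n\geq1$, put $L_n=L_{\psi^{-n}\cE}$ and $W_n=W_{\psi^{-n}\cE}$. By Lemma \ref{lem:transfer}(c), the map $\lin_i(L_n)_\nu$ is block triangular, and its diagonal blocks are the maps $(d_{\psi^a\cE})_\nu$ with $i-n\leq a\leq i-n+c$. So it is invertible for $i>n$ and is not invertible for $i=n$. Hence the last nonzero module $\Tor_i^A(L_n,N)$ occurs for $i=n$.

These Tor modules have finite length. Tensoring with the Koszul complex on $\mathbf y$ therefore raises the top homological degree by exactly $e$. In other words, the complex
$$W_n\Lotimes_B(N\Lotimes_AB)\simeq(L_n\Lotimes_AN)\Lotimes_AB$$
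has its last nonzero homology in degree $n+e$. Let $T$ be a $B$-free resolution of $N\Lotimes_AB$ by finitely generated modules. It is exact in degrees above $e$. Put $N'=\coker(T_{e+1}\to T_e)$, and note that $N'$ does not depend on $n$. For $i\geq1$ we have $\Tor_i^B(W_n,N')\cong H_{i+e}(W_n\otimes_BT)$. So the last nonzero module $\Tor_i^B(W_n,N')$ again occurs for $i=n$.

Let $W_n^*=\Hom_B(W_n,B)$. As $B$ is Gorenstein and $W_n$ is maximal Cohen--Macaulay,
$$D_n:=\RHom_B(N',W_n^*)\simeq\RHom_B(N'\Lotimes_BW_n,B).$$
Since $B$ has finite injective dimension, $D_n$ has bounded cohomology. That is, $\Ext^i_B(N',W_n^*)=0$ for $i\gg0$. Biduality gives $N'\Lotimes_BW_n\simeq\RHom_B(D_n,B)$. If $H^i(D_n)$ vanished for all $i\geq n$, the right side would have no homology in homological degree $n$, which is false. So $\Ext_B^i(N',W_n^*)\neq0$ for some $i\geq n$. Since $n$ is arbitrary, no bound $b$ exists for $N'$.
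\end{proof}

\begin{cor}\label{cor:classical}
The conclusions of Theorem \ref{thm:main} hold for the homogeneous coordinate ring of each of the following smooth varieties, and for all quotients of these rings by homogeneous regular sequences:
\begin{enumerate}[(a)]
\item the K3 surface $X\subset\PP^g$ of Setup \ref{set:K3}, for any $g\geq7$;
\item the spinor tenfold in $\PP^{15}$, the Grassmannian $\Gr(2,6)\subset\PP^{14}$, and the Lagrangian Grassmannian $\operatorname{LG}(3,6)\subset\PP^{13}$;
\item any canonical curve of genus $7$ without a $g^1_4$, of genus $8$ without a $g^2_7$, or of genus $9$ without a $g^1_5$.
\end{enumerate}
\end{cor}

\begin{proof}
For (a), take $A=R$ and $\mathbf x=h$.

For (b), take $g=7$, $8$ and $9$, respectively. Since $H$ has degree $1$ in our normalization, every member of $|H|$ is reduced and irreducible. By Lazarsfeld's theorem \cite{Laz}, the curve $\Gamma$ then has no linear series with negative Brill--Noether number. The three series in Theorem \ref{thm:curves} have Brill--Noether number $-1$, so $\Gamma$ is a transversal linear section of the corresponding homogeneous variety. The coordinate ring $A$ of that variety is Cohen--Macaulay \cite{Ram}. Hence the linear forms $\mathbf x$ cutting out $\Gamma$ form a regular sequence. The quotient $A/(\mathbf x)$ has positive depth, so it is the coordinate ring $\overline R$ of $\Gamma$. Thus Theorem \ref{thm:main} applies.

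By the same argument, the coordinate ring of a curve in (c) is a quotient of one of the rings in (b) by a regular sequence of linear forms.
\end{proof}

Cutting the cone over the spinor tenfold by general linear forms gives examples with an isolated singularity in each dimension from $1$ to $11$. Cutting once more gives a single Artinian Gorenstein ring, with Hilbert series $1+5t+5t^2+t^3$, over which periods are unbounded.

Our argument says nothing about self-extensions, and so has no bearing on the Auslander--Reiten conjecture. It also depends on the existence of K3 linear sections, which most Grassmannians do not have. A module with a linear resolution and constant nonzero Betti numbers can exist only if the $h$-polynomial of the ring vanishes at $-1$. For $\Gr(2,n)$ this happens exactly when $n$ is even. The case $n=4$ is a hypersurface, and $n=6$ is settled above.

\begin{question}
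Does Theorem \ref{thm:main} hold for the Pl\"ucker algebra of $\Gr(2,n)$ for every even $n\geq8$? Is this algebra AB when $n\geq 7$ is odd?
\end{question}

\end{document}
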